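# A factor-7 approximation for minimum-weight spanners in planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le, Solomon, Than, Tóth and Zhang compute, in a weighted planar graph, a spanner of stretch $1+\varepsilon\cdot 2^{O(\log^*(1/\varepsilon))}$ whose weight is within a constant factor of the lightest $(1+\varepsilon)$-spanner. They ask whether the loss in stretch can be avoided. For polynomially bounded integer weights we answer yes, with a polynomial-time 7-approximation that has no loss in stretch. For arbitrary integer weights we obtain the same factor with stretch $1+(1+\delta)\varepsilon$ in time polynomial in the input size and $1/\delta$, and with stretch $1+\varepsilon$ in quasi-polynomial time.

## 1. Introduction

Let $G=(V,E)$ be an $n$-vertex planar graph with weights $w:E\to\{1,\dots,W\}$. A *$t$-spanner* is a spanning subgraph $H$ with $d_H(u,v)\le t\,d_G(u,v)$ for all $u,v$. Let $\mathrm{OPT}_\varepsilon$ be the minimum weight of a $(1+\varepsilon)$-spanner.

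### Previous results

Althöfer, Das, Dobkin, Joseph and Soares [1] showed that the greedy $(1+\varepsilon)$-spanner of a planar graph weighs at most $1+2/\varepsilon$ times a minimum spanning tree. To my knowledge, this is the best previous approximation ratio for general weights when the stretch may not be relaxed. Dragan, Fomin and Golovach [4] gave an approximation scheme for the case where both the stretch and $W$ are constants.

Le, Solomon, Than, Tóth and Zhang [7] proved that computing $\mathrm{OPT}_\varepsilon$ is NP-hard for polynomially bounded weights. Their main theorem is the best previous bicriteria result. In time $\mathrm{poly}(n,1/\varepsilon)$ it gives
$$\text{stretch } 1+\varepsilon\cdot 2^{O(\log^*(1/\varepsilon))}\qquad\text{and weight } O(1)\cdot \mathrm{OPT}_\varepsilon .$$
Their Question 1.1 asks for weight $O(1)\cdot\mathrm{OPT}_\varepsilon$ with stretch $1+\varepsilon$. Rescaling $\varepsilon$ does not achieve this: in their ladder example, an arbitrarily small decrease of $\varepsilon$ multiplies the optimum by $\Theta(1/\varepsilon)$.

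For the related problem of planar length-constrained Steiner forest, recent work [6] obtains a polylogarithmic ratio with slightly relaxed lengths.

### New results

**Theorem 1.** For every rational $\varepsilon>0$, one can deterministically compute a subgraph of weight at most $7\cdot\mathrm{OPT}_\varepsilon$ that is

- **(a)** a $(1+\varepsilon)$-spanner, in time $(nW)^{O(1)}$;
- **(b)** a $(1+(1+\delta)\varepsilon)$-spanner, for any given $\delta\in(0,1]$, in time $(n\log(2W)/\delta)^{O(1)}$;
- **(c)** a $(1+\varepsilon)$-spanner, in time $(n\log(2W))^{O(\log^4 n)}$.

All hidden constants are absolute. The time bounds omit only the computation of the numbers $\lfloor\varepsilon w(e)\rfloor$.

Part (b) improves the factor $2^{O(\log^*(1/\varepsilon))}$ in the main theorem of [7] to $1+1/\mathrm{poly}(n)$, for all weights. Part (a) answers their question for polynomially bounded weights, and part (c) answers it for all weights in quasi-polynomial time.

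Two limitations remain. I do not obtain stretch exactly $1+\varepsilon$ in polynomial time when the weights are superpolynomial. Also, the exponents in (a) and (b) are much larger than in [7], and I have not optimized them.

### Method

Triangulate $G$, and route each edge along a shortest path in an optimal spanner $H$. Around each face this gives three paths. We show that the unshared parts of these paths, summed over *all* faces, weigh at most $4w(H)$ (Section 3).

It follows that the paths change little in total as one moves along a spanning tree of the dual, which can be chosen without knowing $H$ (Section 4). A dynamic program on this tree pays for an edge only where it enters or leaves the current path (Section 5). A balanced recursion keeps only a constant number of distance bounds in each state (Sections 6 and 7).

The laminarity observation in Section 3 is from [7]. The recursion borrows ideas from top trees [2] and from Eppstein's offline dynamic algorithms [5]. The notion of excess of a path comes from orienteering [3]. Apart from textbook facts, the only external result used is the greedy bound of [1].

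## 2. Reduction to a technical theorem

Write $d=d_G$, and write $d_H(e)$ for the distance in $H$ between the ends of $e$. We may assume that $G$ is simple and connected, with $n\ge3$.

We may also assume that **every edge is a shortest path between its ends**. In any spanner, an edge with $w(e)>d(e)$ can be replaced by a shortest path. Deleting all such edges therefore changes neither $d$ nor $\mathrm{OPT}_\varepsilon$.

Let $T$ be a minimum spanning tree. Suppose each edge has an integer *slack* $s(e)\in[0,nW]$. Call a spanning subgraph $H$ *feasible* if $d_H(e)\le w(e)+s(e)$ for all $e\in E$. Define
$$\Psi=\min_{H\text{ feasible}}\Big(4w(H)+2\sum_{e\in T}d_H(e)\Big).$$

**Theorem 2.**

- **(i)** For $\delta\in(0,1]$, in time $(n\log(2W)/\delta)^{O(1)}$ one can compute a subgraph $X$ with $w(X)\le\Psi$ and $d_X(e)\le w(e)+(1+\delta)s(e)$ for all $e\in E$.
- **(ii)** In time $(n\log(2W))^{O(\log^4n)}$ one can compute a feasible $X$ with $w(X)\le\frac{21}{20}\Psi$.

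*Proof of Theorem 1.* If $\varepsilon\ge1/3$, use the greedy spanner, since $1+2/\varepsilon\le7$.

Otherwise put $s(e)=\lfloor\varepsilon w(e)\rfloor$. It suffices to check stretch on edges, and distances are integers. So the feasible subgraphs are exactly the $(1+\varepsilon)$-spanners, and
$$\Psi\le4\,\mathrm{OPT}_\varepsilon+2(1+\varepsilon)w(T)\le\tfrac{20}{3}\,\mathrm{OPT}_\varepsilon .$$
Thus (i) gives (b), and (ii) gives (c). For (a), apply (i) with $\delta=1/W$. Then $\delta s(e)<1$, so $X$ is feasible by integrality. ∎

Theorem 2 also handles an arbitrary slack on each edge. Adding $T$ to a lightest feasible subgraph $H^*$ shows that $\Psi\le4w(H^*)+6w(T)\le10w(H^*)$.

### Canonical paths

For the rest of the paper, fix a subgraph $H$ attaining $\Psi$. It is connected, and it is used only in the analysis.

Break ties among shortest paths of $H$ by adding $2^{-i}$ to the weight of its $i$-th edge. The resulting unique shortest path from $u$ to $v$ is the *canonical path* $\gamma(u,v)$. It is also shortest for $w$, and all lengths below refer to $w$.

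Two canonical paths coincide between any two common vertices. Hence:

**(U)** The intersection of any family of canonical paths is empty, a single vertex, or a common subpath.

Every edge of $H$ is the canonical path between its ends. Otherwise, deleting it would preserve all distances and contradict the choice of $H$.

## 3. The paths around faces mostly cancel

Add unweighted dummy edges to $G$ to obtain a simple plane triangulation $\widehat G$. Dummy edges are never used in a solution. "Face" always means a face of $\widehat G$, including the outer face. For an edge $e=uv$ of $\widehat G$, let $\gamma_e$ be the undirected path $\gamma(u,v)$.

Consider a face $F$ with corners $x,y,z$. By (U), the path $\gamma(x,y)$ meets $\gamma(x,z)$ in an initial part, and meets $\gamma(z,y)$ in a final part. This has two consequences.

* The edges of $\gamma(x,y)$ that lie on neither of the other two paths form a subpath, possibly empty. Call it the *private part* of $\gamma_{xy}$ in $F$.
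* Any two of $\gamma(x,y),\gamma(y,z),\gamma(z,x)$ traverse their common edges in opposite directions. Hence no edge lies on all three.

Let $\kappa(F)$ be the total weight of the three private parts.

**Lemma 3.** $\displaystyle\sum_F\kappa(F)\le4w(H)$.

*Proof.* Let $N=E(\widehat G)\setminus E(H)$. For $e\in N$, the cycle $Z_e=\gamma_e+e$ is simple, and $e$ is its only edge in $N$. Let the *region* $\Omega_e$ be the set of faces inside $Z_e$. Of the two faces incident with $e$, call the one in $\Omega_e$ $\mathrm{in}(e)$ and the other $\mathrm{out}(e)$.

**Step 1: the regions are laminar.** For $e\neq e'$ we have $Z_e\cap Z_{e'}=\gamma_e\cap\gamma_{e'}$. By (U), the point set $Z_{e'}\setminus Z_e$ is connected, so it lies in one open side of $Z_e$. The other open side avoids $Z_{e'}$, so it lies within one side of $Z_{e'}$. Thus some side of $Z_e$ is disjoint from some side of $Z_{e'}$. Since the two exteriors meet, $\Omega_e$ and $\Omega_{e'}$ are disjoint or nested.

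As $e\notin Z_{e'}$, laminarity gives, for $e'\ne e$,
$$\mathrm{in}(e)\in\Omega_{e'}\iff\mathrm{out}(e)\in\Omega_{e'}\iff\Omega_{e'}\supsetneq\Omega_e. \tag{1}$$
If a face $F$ lies in some region, let $m(F)\in N$ be the edge of the smallest such region. By (1), $m(\mathrm{in}(e))=e$, so the faces $\mathrm{in}(e)$ are distinct. Call all other faces *free*.

**Step 2: input paths.** A *dart* is an oriented edge. The darts with left face in $\Omega_e$ and right face outside $\Omega_e$ form an orientation of the cycle $Z_e$. Let $\vec\gamma_e$ be the resulting orientation of $\gamma_e$. The *input paths* of a face $F$ are

* each dart of $H$ with left face $F$, viewed as a one-edge path;
* each path $\vec\gamma_e$ with $e\in N$ and $\mathrm{out}(e)=F$.

Equivalently, they are the paths $\gamma(u,v)$ for the three darts $(u,v)$ with left face $F$, omitting the dart of $e$ when $F=\mathrm{in}(e)$. So the three input paths of a free face form a closed walk in $H$. The two input paths of $\mathrm{in}(e)$ form a walk in $H$ between the ends of $e$.

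Let $I(F)$ be the total weight of the input paths of $F$, and let $Y=\sum_{e\in N}w(\gamma_e)$. Each dart of $H$ and each $\vec\gamma_e$ is an input path exactly once. Also, $I(\mathrm{in}(e))\ge w(\gamma_e)$, because $\gamma_e$ is shortest in $H$. Therefore
$$\sum_F I(F)=2w(H)+Y,\qquad \sum_{F\text{ free}}I(F)\le2w(H). \tag{2}$$

**Step 3: overlaps.** For each input path of $F$, take the weight of its darts that lie on $\vec\gamma_{m(F)}$. Let $J(F)$ be the sum of these weights, with $J(F)=0$ if $m(F)$ is undefined. We claim that
$$\sum_F J(F)\ge Y. \tag{3}$$
It suffices to show that each dart $f$ of each $\vec\gamma_e$ lies on an input path of some face $F$ with $m(F)=e$.

Let $F_0\in\Omega_e$ be the left face of $f$. If $m(F_0)=e$, take $F=F_0$. Otherwise, let $\Omega_{e'}$ be the largest region with $F_0\in\Omega_{e'}\subsetneq\Omega_e$. The right face of $f$ is outside $\Omega_e$, hence outside $\Omega_{e'}$. So $f$ lies on $\vec\gamma_{e'}$, which is an input path of $\mathrm{out}(e')$. By (1), $m(\mathrm{out}(e'))=e$. This proves (3).

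Next, every free face satisfies
$$J(F)\le I(F)/2. \tag{4}$$
To see this, assume $m(F)$ is defined, and consider the distance in $H$ from the first vertex of $\vec\gamma_{m(F)}$. A dart of this shortest path increases the distance by exactly its weight. Any other dart of $H$ decreases it by at most its weight. Summing around the closed walk of input paths gives $0\ge J(F)-(I(F)-J(F))$.

**Step 4: summation.** If $F=\mathrm{in}(e)$, an edge shared by $\gamma_e$ and an input path is private to neither. Since no edge lies on all three paths,
$$\kappa(F)\le I(F)+w(\gamma_e)-2J(F).$$
If $F$ is free, (4) gives $\kappa(F)\le I(F)\le 2I(F)-2J(F)$. Summing, and using (2) and (3),
$$\sum_F\kappa(F)\le\sum_FI(F)+Y-2\sum_FJ(F)+\sum_{F\text{ free}}I(F)\le4w(H).\qquad∎$$

## 4. The demand tree and its strands

We build a tree $D$ from $\widehat G$ and $T$ alone. To distinguish it from $G$, we call its vertices *nodes* and its edges *links*.

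Start with one node per face. For each edge of $\widehat G$ not in $T$, add the dual link joining its two faces. By planar duality, this is a tree. Then, for each face $F$ and each side $e$ of $F$:

* attach to $F$ a pendant path of $n$ links, called a *private tail*;
* if $e\in T$, attach a second pendant path of $n$ links, called a *tree tail*.

The tree $D$ has $O(n^2)$ nodes and maximum degree 6. An edge $e\in E\setminus T$ is *represented* by its dual link. An edge $e\in T$ is represented by the first link of each of its two tree tails.

For the analysis, assign to each link $c$ a possibly empty canonical path $\gamma_c$, as follows.

* The link dual to $e$ gets $\gamma_e$.
* Consider a tail for the side $e$ of $F$. Let $\pi$ be the private part of $\gamma_e$ in $F$ if it is a private tail, and let $\pi=\gamma_e$ if it is a tree tail. The $j$-th link from $F$ gets $\pi$ with its first $j-1$ edges removed. In particular, the last link gets no edges.

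Thus $\gamma_c=\gamma_e$ whenever $c$ represents $e$.

At a face node, each edge $f$ of $H$ lies on either zero or two of the six incident paths. Hence the links $c$ with $f\in\gamma_c$ form node-disjoint paths in $D$. Each maximal such path, labelled by $f$, is a *strand* of weight $w(f)$.

No strand ends at a face node, and each edge of $\pi$ produces one strand end on its tail. Consequently:

* **each node is an end of at most one strand;**
* the total weight $\Phi$ of strand ends, counting both ends of each strand, satisfies
$$\Phi=\sum_F\kappa(F)+2\sum_{e\in T}d_H(e)\le\Psi \tag{5}$$
by Lemma 3.

Identify the edges of $\gamma_c$ with the strands through $c$. A *segment on $c$* is a nonempty set of strands through $c$ whose labels form a subpath of $\gamma_c$. We also regard a segment as that path of $G$.

For distinct links $a,b$, let $\Gamma(a,b)$ be the set of strands through both. Their labels are the edges common to all $\gamma_c$, where $c$ ranges over the path of $D$ from $a$ to $b$ inclusive. By (U), **$\Gamma(a,b)$ is either empty or a segment on each such link $c$.**

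## 5. The dynamic program

The algorithm takes an integer $K\ge1$, a precision $\theta$ with $1/\theta$ a positive integer, and a length limit $\ell(e)$ for each $e\in E$.

Regard a set $A$ of triples $(u,v,L)$ as an undirected weighted multigraph on $V$. Write $A\vdash A'$ if $d_A(u,v)\le L$ for every $(u,v,L)\in A'$. This relation is transitive. An edge $uv$ of $G$ is regarded as the triple $(u,v,w(uv))$.

If a link $c$ represents $e=uv$, put $\mathrm{dem}(c)=\{(u,v,\ell(e))\}$. For all other links put $\mathrm{dem}(c)=\emptyset$.

A *bound* is a triple $(u,v,L)$ such that $L-d(u,v)$ is either $0$ or a power of $1+\theta$ in $[1,2nW]$. There are $O(n^2\log(2nW)/\theta)$ bounds. For a set $B$ of bounds, let
$$\mathrm{price}(B)=\sum_{(u,v,L)\in B}d(u,v).$$

A *cluster* $C$ is a nonempty connected set of nodes of $D$. Its boundary $\partial C$ is the set of links with exactly one end in $C$. Links with both ends in $C$ are *inner*.

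A *state* $(C,P,R)$ consists of a cluster and two sets of bounds, with $|\partial C|,|P|,|R|\le K$. The *promises* $P$ may be used by the demands inside $C$. The *requests* $R$ must be met without using the promises.

Define the value of a state as follows.

* If $|C|=1$, then $\mathrm{val}(C,P,R)=\mathrm{price}(R)$.
* Otherwise, $\mathrm{val}(C,P,R)$ is the minimum of
$$\mathrm{val}(C_1,P_1,R_1)+\mathrm{val}(C_2,P_2,R_2)+\mathrm{price}(B).$$
The minimum ranges over all inner links $c$ splitting $C$ into $C_1,C_2$, all states $(C_i,P_i,R_i)$, and all sets $B$ of at most $K$ bounds, subject to
$$R_1\cup R_2\vdash R, \tag{6}$$
$$P\cup R_1\cup R_2\cup B\ \vdash\ P_1\cup P_2\cup\mathrm{dem}(c). \tag{7}$$
The value is infinite if there is no such choice.

The *root state* is $(V(D),\emptyset,\emptyset)$.

**Lemma 4.** If the root state has finite value, then in time $(n\log(2W)/\theta)^{O(K)}$ one can find $X\subseteq E$ of weight at most that value, with $d_X(e)\le\ell(e)$ for all $e\in E$.

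*Proof.* A cluster is determined by its boundary and one of its nodes. Hence the numbers of states and transitions are within the stated time bound. Conditions (6) and (7) are checked by shortest-path computations on numbers of polynomial bit length. We process states in increasing order of $|C|$.

For each state of finite value, we construct an edge set $X$ of weight at most that value such that
$$X\vdash R,\qquad X\cup P\vdash\mathrm{dem}(c')\quad\text{for every inner link }c'\text{ of }C.$$
For a single node, take a shortest path of $G$ for each request.

Otherwise, take an optimal transition. Let $X$ be the union of the two recursive solutions $X_1,X_2$ and a shortest path for each bound in $B$. Then $X\vdash R_1\cup R_2\cup B$, so $X\vdash R$ by (6). By (7), $X\cup P$ implies $\mathrm{dem}(c)$ and both sets $X_i\cup P_i$. It therefore implies the demands inside $C_1$ and $C_2$ as well.

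At the root, $P$ is empty and every edge of $G$ is represented by an inner link. ∎

It remains to bound the value of the root state, which we do by exhibiting a recursion built from the strands.

## 6. Splitting a cluster

A strand is *open* for $C$ if exactly one of its ends lies in $C$. Since $C$ is connected, an open strand passes through exactly one boundary link. Any other strand through a boundary link passes through exactly two, and has no end in $C$.

A *piece system* $\Pi$ for $C$ is a partition of its open strands into segments on boundary links, called *pieces*. The root cluster has the empty piece system.

Let $c$ be an inner link splitting $C$ into $C_1,C_2$. Put $k=|\partial C|$ and $\partial_i=\partial C\cap\partial C_i$. The strands through $c$ that have an end in $C$ fall into $k+1$ *groups*:

* $O_0$ consists of those with both ends in $C$;
* $O_a$, for $a\in\partial C$, consists of those that are open for $C$ and pass through $a$.

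Every other strand through $c$ uses one link of $\partial_1$ and one link of $\partial_2$. We therefore have the disjoint unions
$$\Gamma(a,c)=O_a\sqcup\bigsqcup_{b\in\partial_{3-i}}\Gamma(a,b)\qquad(a\in\partial_i), \tag{8}$$
$$\gamma_c=O_0\sqcup\bigsqcup_{a\in\partial C}O_a\sqcup\bigsqcup_{a\in\partial_1,\ b\in\partial_2}\Gamma(a,b). \tag{9}$$

Given $\Pi$, form a collection $\Pi'$ of pieces in two steps.

1. For each $a\in\partial C$ with $\Gamma(a,c)\neq\emptyset$, cut the pieces on $a$ at the two endpoints of the subpath $\Gamma(a,c)$. This adds at most $2k$ pieces.
2. The group $O_0$ is what remains of $\gamma_c$ after removing the at most $k$ subpaths $\Gamma(a,c)$. Add its at most $k+1$ maximal segments as new pieces.

Thus $|\Pi'|\le|\Pi|+3k+1$. **Every old piece and every group is a disjoint union of pieces of $\Pi'$.**

Let $\Pi_i$ consist of the pieces of $\Pi'$ whose strands have an end in $C_i$. This is well defined and is a piece system for $C_i$, as the three possible cases show:

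* A piece on $a\in\partial_i$ that is disjoint from $\Gamma(a,c)$ has all its strands ending in $C_i$.
* A piece on $a\in\partial_i$ that is contained in $\Gamma(a,c)$ has all its strands ending in $C_{3-i}$, and is a segment on $c$.
* A piece of $O_0$ is a segment on $c$ and belongs to both systems.

All these properties, except the count, survive if pieces of $\Pi'$ are cut further. Note that $\Pi'=\Pi_1\cup\Pi_2$.

We choose $c$ using the following standard fact.

**Lemma 5.** Suppose $|C|\ge2$, and the nodes of $C$ have nonnegative masses, each at most $\mu$, with total $M$. Then some inner link leaves mass at most $(5M+\mu)/6$ on each side.

*Proof.* Take a centroid $x$, so that each component of $C-x$ has mass at most $M/2$. There are at most six components, so the heaviest has mass at least $(M-\mu)/6$. Cut the link joining it to $x$. ∎

**Lemma 6.** Define $\mathrm{size}(C,\Pi)=36|\partial C|+|\Pi|$. If $|C|\ge2$ and $\mathrm{size}(C,\Pi)\le816$, then $c$ can be chosen so that $\mathrm{size}(C_i,\Pi_i)\le816$ for $i=1,2$.

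*Proof.* Choose one strand from each piece, and mark its end in $C$. Distinct pieces mark distinct nodes. Give each node mass 36 for each incident boundary link, plus 1 if it is marked. The total mass is $M=\mathrm{size}(C,\Pi)$. Each node has an inner link, so its mass is at most $5\cdot36+1=181$. Choose $c$ by Lemma 5.

A piece of $\Pi'$ containing a chosen strand goes to the side containing that strand's mark. There are at most $3k+1$ other pieces. Each side also gains the boundary link $c$. Since $3k\le M/12$,
$$\mathrm{size}(C_i,\Pi_i)\le\frac{5M+181}{6}+36+3k+1\le\frac{11}{12}M+68\le816.\qquad∎$$

## 7. Proof of Theorem 2(i)

### Rounding

The *excess* of a path $S$ with ends $u,v$ is the nonnegative integer $\mathrm{ex}(S)=w(S)-d(u,v)$.

For an integer *level* $r\ge0$ with $(1+\theta)^{r+1}\le2$, let $[S]_r$ be the bound $(u,v,L)$ with the least $L$ satisfying $L\ge d(u,v)+(1+\theta)^r\mathrm{ex}(S)$. It exists, and
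$$L\le d(u,v)+(1+\theta)^{r+1}\mathrm{ex}(S)=w(S)+\big((1+\theta)^{r+1}-1\big)\mathrm{ex}(S). \tag{10}$$

**Lemma 7.** If the edges of a path $S$ are partitioned into subpaths $S_1,\dots,S_m$, and $r_1,\dots,r_m<r$, then $\{[S_1]_{r_1},\dots,[S_m]_{r_m}\}\vdash\{[S]_r\}$.

*Proof.* The triangle inequality gives $\sum_i\mathrm{ex}(S_i)\le\mathrm{ex}(S)$. The given bounds form a path between the ends $u,v$ of $S$. By (10), its length is at most
$$w(S)+\big((1+\theta)^r-1\big)\mathrm{ex}(S)=d(u,v)+(1+\theta)^r\mathrm{ex}(S).\qquad∎$$

### The recursion

Decreasing $\delta$ by at most a factor of two, assume that $1/\delta$ is an integer. Put $h=|V(D)|$, and run the dynamic program with
$$K=816,\qquad\theta=\frac{\delta}{8h},\qquad\ell(e)=w(e)+(1+\delta)s(e).$$
Then $(1+\theta)^{2h+1}\le\exp(3\delta/8)\le1+\delta\le2$, so all levels up to $2h$ are available.

Starting at the root cluster, split according to Lemma 6 until only single nodes remain. The depth is at most $h$. To a cluster $C$ at depth $j$, with piece system $\Pi$, assign
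$$R=\{[S]_{h-j}:S\in\Pi\},$$
$$P=\{[\Gamma(a,b)]_{h+j}: a,b\in\partial C\text{ distinct},\ \Gamma(a,b)\ne\emptyset\}.$$
We have $|R|\le816$, $|\partial C|\le22$ and $|P|\le\binom{22}{2}$, so $(C,P,R)$ is a state. At depth 0 it is the root state.

We check that each split, at a depth $j<h$, is a valid transition with $B=\emptyset$. The set $R_1\cup R_2$ contains every piece of $\Pi'$ at level $h-j-1$.

* **Requests.** Each piece of $\Pi$ is partitioned into pieces of $\Pi'$. Lemma 7 gives (6).
* **Promises.** The bounds in $P_i$ have level $h+j+1$. Those for two old boundary links already occur in $P$ at level $h+j$. Those for a pair $(a,c)$ follow from $P\cup R_1\cup R_2$ by (8) and Lemma 7.
* **Demand.** Suppose $c$ represents $e$. By (9) and Lemma 7, $P\cup R_1\cup R_2\vdash\{[\gamma_e]_{2h}\}$. Since $H$ is feasible, $\mathrm{ex}(\gamma_e)\le s(e)$. By (10), the length of this bound is at most $\ell(e)$.

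The last two items give (7).

A single node $x$ has at most one open strand, namely the strand ending at $x$. The value of its state is the weight of that strand, or zero if there is none. Summing over all nodes shows that the root value is at most $\Phi$, and $\Phi\le\Psi$ by (5). Lemma 4 completes the proof. ∎

## 8. Proof of Theorem 2(ii)

We now cancel the rounding error. At each split we cut the groups into light pieces. In each group we buy a true shortest path for the piece of largest excess. The length saved there pays for rounding the other pieces of the group.

**Parameters.** Split clusters by Lemma 5 with unit masses. Each side has at most $(5|C|+1)/6\le\frac{11}{12}|C|$ nodes, so the depth is at most
$$h=\lceil\log_{12/11}|V(D)|\rceil=O(\log n).$$
A cluster at depth $j$ has at most $j$ boundary links. Hence every split has $k\le h-1$, and so has at most $h$ groups. Put
$$q=20h^2,\qquad p=h(3h+2q),$$
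and run the dynamic program with
$$K=2hp=O(\log^4n),\qquad\theta=\frac1{2hp},\qquad\ell(e)=w(e)+s(e).$$
Note that $(1+\theta)^h\le\exp(1/(2p))\le1+1/p$.

**Finer pieces.** At a split, form $\Pi'$ as in Section 6, and let $\omega$ be the total weight of all groups. If $\omega>0$, lay the pieces of the groups end to end along $[0,\omega]$. For each point $i\omega/q$ with $0<i<q$, choose an edge covering that point and cut at both ends of the edge.

This adds at most $2q$ pieces. Afterwards, every piece in a group is a single edge or has weight at most $\omega/q$. Define $\Pi_1,\Pi_2$ from this refined $\Pi'$. Each split adds at most $3h+2q$ pieces, so $|\Pi'|\le p$ throughout.

**Requests.** At depth $j$, use $R=\{[S]_{h-j}:S\in\Pi\}$ as before. Lemma 7 again gives (6). By (10), each $S\in\Pi'$ has a bound in $R_1\cup R_2$ of length at most
$$w(S)+\mathrm{ex}(S)/p. \tag{11}$$

**Purchases.** In each nonempty group $O$, choose a piece $S_O$ of maximum excess, with ends $u,v$. If its excess is positive, put $(u,v,d(u,v))$ in $B$. Single edges have excess zero, so in this case $w(S_O)\le\omega/q$. Therefore
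$$|B|\le h,\qquad \mathrm{price}(B)\le h\omega/q. \tag{12}$$

In either case, $R_1\cup R_2\cup B$ contains a bound for $S_O$ of length $w(S_O)-\mathrm{ex}(S_O)$. By (11), the bounds for the fewer than $p$ other pieces of $O$ exceed their weights by at most $\mathrm{ex}(S_O)$ in total. Hence:

**(G)** For each group $O$, the set $R_1\cup R_2\cup B$ contains one bound for each piece of $O$ such that the lengths sum to at most $w(O)$.

**Promises.** Let $P=\emptyset$ at the root. At each split let
$$P_1=P_2=P\cup R_1\cup R_2\cup B.$$
Each split adds at most $p+h\le2p$ bounds, so all promise sets have size at most $K$. The part of (7) concerning $P_1\cup P_2$ holds trivially.

For the demands, we maintain the following invariant. For distinct $a,b\in\partial C$ with $\Gamma(a,b)\ne\emptyset$, the distance in $P$ between the ends of $\Gamma(a,b)$ is at most $w(\Gamma(a,b))$.

The invariant is vacuous at the root. At a split, (8) and (9) express $\Gamma(a,c)$ and $\gamma_c$ as disjoint unions of *entire* groups and of segments covered by the invariant. By (G), the set $P\cup R_1\cup R_2\cup B$ therefore joins the ends of each of these paths with length at most its weight.

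For the paths $\Gamma(a,c)$, this gives the invariant for both children, since old pairs are inherited. For $\gamma_c$, it gives $\mathrm{dem}(c)$, because $w(\gamma_e)\le\ell(e)$ whenever $c$ represents $e$. So (7) holds.

**Cost.** Single nodes contribute $\Phi$, as in Section 7. Every strand in a group has an end in the cluster being split, and clusters at the same depth are disjoint. Hence the values $\omega$ at any one depth sum to at most $\Phi$. By (12), all purchases together cost at most
$$h\cdot h\Phi/q=\Phi/20.$$
The root value is thus at most $\frac{21}{20}\Psi$. Lemma 4 gives a feasible subgraph of at most this weight, in time $(n\log(2W))^{O(\log^4n)}$. ∎
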